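\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\J}{\mathcal{J}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\per}{per}

\begin{document}

\title[A conformal chessboard estimate]{A conformal chessboard estimate and the sharp Hardy--Littlewood--Sobolev inequality for interacting fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the sharp HLS inequality from the two-point function to the whole generating functional of a reflection positive, conformally invariant field. Any non-sharp bound improves to the sharp one, and the optimizers are the classical bubbles. Examples are the critical Ising model and the two-component Coulomb gas. The proof rests on a chessboard estimate for the M\"obius group.
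\end{abstract}

\maketitle

\section{Introduction and main result}

Let $0<\lambda<N$ and $p=2N/(2N-\lambda)$. The sharp Hardy--Littlewood--Sobolev inequality of Lieb \cite{Li} says that, for given $\|f\|_p$, the functional
$$
I_\lambda[f]:=\iint_{\R^N\times\R^N}\frac{\overline{f(x)}\,f(y)}{|x-y|^{\lambda}}\,dx\,dy
$$
is largest precisely for the \emph{bubbles}
\begin{equation}\label{eq:bubble}
f(x)=\alpha\left(\beta+|x-y|^2\right)^{-(2N-\lambda)/2}.
\end{equation}
The proofs in \cite{Li,CaLo} use rearrangements. For $\lambda\geq N-2$, Frank and Lieb \cite{FrLi1,FrLi2} obtained the result from conformal invariance and reflection positivity, with the help of a geometric lemma going back to Li and Zhu \cite{LZh}.

These two properties are the basic axioms of unitary conformal field theory. In that language $|x-y|^{-\lambda}$ is the two-point function of a scalar field $\phi$ of dimension $\lambda/2$, and $\lambda\geq N-2$ is the unitarity bound. Thus $I_\lambda$ is the first non-trivial term of
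$$
Z(f)=\Big\langle e^{\int f\phi}\Big\rangle=\sum_{n\geq0}\frac1{n!}\int\langle\phi(x_1)\cdots\phi(x_n)\rangle\,f(x_1)\cdots f(x_n)\,dx\,,
$$
the partition function of the theory perturbed with the position dependent coupling $f$. For a Gaussian field $Z=\exp(I_\lambda/2)$. We shall show that Lieb's theorem persists for non-Gaussian fields: \emph{at given $\|f\|_p$, the partition function is maximized by bubbles, and by nothing else.} Apart from the two axioms we need only a bound with an arbitrary constant. No formula for the correlations enters.

Sharp multilinear versions of the HLS inequality were found by Beckner \cite{Be} and Morpurgo \cite{Mo}. They concern products of decreasing functions of the distances, to which rearrangement inequalities apply. The correlations of an interacting field, such as \eqref{eq:ising} and \eqref{eq:coulomb} below, are not of this kind. The argument of \cite{FrLi1} is our starting point, but it requires an optimizer, and then either strictness of reflection positivity or unique continuation. None of this is available for a general field. We replace it by an analogue for the M\"obius group of the chessboard estimate of statistical mechanics \cite{FrIsLiSi}.

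It is convenient to pass to $\Sph^N\subset\R^{N+1}$ by stereographic projection. We write $d\omega$ for the uniform probability measure, and we keep the symbol $I_\lambda$ for the form with kernel $|\omega-\eta|^{-\lambda}$, summed over components if $f$ is vector-valued. A M\"obius map $\gamma$, of either orientation and with Jacobian $\J_\gamma>0$, acts isometrically on $L^p=L^p(\Sph^N;\R^k)$ by
$$
f_\gamma:=\J_\gamma^{1/p}\,f\circ\gamma\,.
$$
Vectors $v\in\R^k$ are identified with constant functions. The bubbles of norm $R$ form the set $\mathcal B_R:=\{v_\gamma:\ |v|=R,\ \gamma\text{ M\"obius}\}$. For $e\in\Sph^N$ let $H_e:=\{\omega\cdot e>0\}$ and $\theta_e\omega:=\omega-2(\omega\cdot e)e$. The \emph{fold} $f^e$ of a function $f$ equals $f$ on $H_e$ and $f\circ\theta_e$ on $H_{-e}$.

We consider functionals
$$
Z(f)=1+\sum_{n\geq2}Z_n[f]\,,
$$
where $Z_n$ is a real, continuous, homogeneous polynomial of degree $n$ on $L^p$ and $Z_2$ is a positive multiple of $I_\lambda$. Our assumptions are:
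\begin{itemize}
\item[(A)] $Z_n[f_\gamma]=Z_n[f]$ for all M\"obius maps $\gamma$.
\item[(B)] There are $C,R_0>0$ with $|Z_n[f]|\leq C\,(\|f\|_p/R_0)^n$ for all $n$ and $f$.
\item[(C)] If $\|f^{\pm e}\|_p<R_0$, then $Z(f^{\pm e})\geq0$ and $Z(f)^2\leq Z(f^e)\,Z(f^{-e})$.
\end{itemize}
Condition (C) is the Schwarz inequality for the Osterwalder--Schrader inner product \cite{OsSc,GlJa}. Here is our main result.

\begin{theorem}[Nonlinear HLS inequality]\label{main}
Let $N,k\geq1$, let $Z$ satisfy \emph{(A)--(C)} and let $0<R<R_0$. Put $Z_*(R):=\max_{|v|=R}Z(v)$.
\begin{itemize}
\item[(i)] If $\|f\|_p=R$, then
\begin{equation}\label{eq:main}
\log|Z(f)|\leq\int_{\Sph^N}\log Z\Big(R\,\frac{f(\omega)}{|f(\omega)|}\Big)\,\frac{|f(\omega)|^p}{R^p}\,d\omega\leq\log Z_*(R)\,.
\end{equation}
\item[(ii)] There is a $c>0$, depending on $Z$ and $R$, such that for $\|f\|_p\leq R$
\begin{equation}\label{eq:stab}
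Z(f)\leq Z_*(R)-c\inf_{b\in\mathcal B_R}\|f-b\|_p^2\,.
\end{equation}
In particular, the maximizers of $Z$ in this ball are exactly the functions $v_\gamma$ with $|v|=R$ and $Z(v)=Z_*(R)$.
\item[(iii)] For every unit vector $v$ the function $M\mapsto\log Z(M^{1/p}v)$ is finite, increasing and convex on $[0,R_0^p)$.
\end{itemize}
\end{theorem}

For $Z=\exp(I_\lambda/2)$ this contains the theorem of \cite{FrLi1} and, in the same range of $\lambda$, Carlen's stability theorem \cite{Ca}. We describe two non-Gaussian cases, written on $\R^N$.

The first is the critical planar Ising model in a real magnetic field $f$. Here $N=2$, $\lambda=1/4$, $p=16/15$ and
\begin{equation}\label{eq:ising}
Z(f)=\sum_{n\geq0}\frac1{(2n)!}\int\Bigg(2^{-n}\!\!\sum_{\substack{\epsilon\in\{\pm1\}^{2n}\\ \sum\epsilon_j=0}}\ \prod_{i<j}|x_i-x_j|^{\epsilon_i\epsilon_j/2}\Bigg)^{1/2}\prod_{j=1}^{2n}f(x_j)\,dx\,.
\end{equation}
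This is the moment generating functional of the magnetization field of \cite{CaGaNe}, suitably normalized. The second is the neutral two-component Coulomb gas, or sine-Gordon model \cite{Fr}, with complex activity $f$. Here $N\in\{1,2\}$, $0<\lambda<N$ and
\begin{equation}\label{eq:coulomb}
Z(f)=\sum_{n\geq0}\frac1{(n!)^2}\int\frac{\prod_{i<j}|x_i-x_j|^\lambda|y_i-y_j|^\lambda}{\prod_{i,j}|x_i-y_j|^\lambda}\prod_{j=1}^nf(x_j)\overline{f(y_j)}\,dx\,dy\,.
\end{equation}

\begin{corollary}\label{examples}
Let $Z$ be given by \eqref{eq:ising} or \eqref{eq:coulomb}, and let $b$ be the positive multiple of $(1+|x|^2)^{-(2N-\lambda)/2}$ with $\|b\|_p=1$. Then
$$
Z(f)\leq Z(\|f\|_p\,b)\qquad\text{for all}\ f\in L^p(\R^N)\,,
$$
with equality exactly for the functions \eqref{eq:bubble}.
\end{corollary}

In Subsection \ref{sec:det} we also obtain a sharp bound for Birman--Schwinger determinants in $\R^3$.

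\begin{remark}
The theorem concerns the sum $Z$. We do not know whether bubbles also maximize each even term $Z_n$ separately.

Part (iii) says that, at fixed coupling, $\log Z$ on a round sphere is a convex function of the volume. For $N=2$ physicists expect the asymptotics $aM-\frac16(c_{UV}-c_{IR})\log M+O(1)$ as $M\to\infty$. Granting this expansion, which we neither prove nor use, convexity gives Zamolodchikov's inequality $c_{UV}\geq c_{IR}$ \cite{Za}.
\end{remark}

\subsection*{Outline of the proof of Theorem \ref{main}}

We separate the size of $f$ from its direction. Given a non-empty compact convex set $K\subset\R^k$, let $X$ be the set of pairs $(\rho,\tau)$, where $\rho$ is a probability density on $\Sph^N$ and $\tau:\Sph^N\to K$ is measurable. We give $X$ the topology of $L^1\times L^1$ and write $\gamma^*\rho:=\J_\gamma\,\rho\circ\gamma$. The heart of the paper is a purely geometric statement.

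\begin{theorem}[Conformal chessboard estimate]\label{chess}
Let $F:X\to\R$ be bounded and continuous. Assume that $F(\gamma^*\rho,\tau\circ\gamma)=F(\rho,\tau)$ for all M\"obius maps $\gamma$, and that
\begin{equation}\label{eq:submean}
F(\rho,\tau)\leq\tfrac12\left(F(\rho^e,\tau^e)+F(\rho^{-e},\tau^{-e})\right)\qquad\text{whenever}\ \int_{H_e}\rho\,d\omega=\tfrac12\,.
\end{equation}
Then $F(\rho,\tau)\leq\max_{v\in K}F(1,v)$ for all $(\rho,\tau)\in X$.
\end{theorem}

Neither the existence of a maximizer nor any strictness in \eqref{eq:submean} is assumed. Rotation invariance would not be enough, as the example $F=\int|\rho-1|\,d\omega$ shows.

The second ingredient deals with the cases of equality.

\begin{theorem}[Isolation of the bubbles]\label{isol}
Let $Z$ satisfy \emph{(A)--(C)} and let $0<R<R_0$. Assume that $Z(f)\leq Z_*(R)$ for $\|f\|_p\leq R$, and that $\frac{d}{dt}Z(tv)>0$ for $|v|=1$ and $0<t\leq R$. Then \eqref{eq:stab} holds for some $c>0$.
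\end{theorem}

To prove it we first use (C) to see that the Hessian at a maximizing bubble is non-degenerate transversally to $\mathcal B_R$. A second application of Theorem \ref{chess} then excludes near-maximizers away from $\mathcal B_R$.

Taking these two theorems for granted, we deduce the main result.

\begin{proof}[Proof of Theorem \ref{main}]
Let $K$ be a closed ball around $0$ of radius less than $R_0$. By (C) we have $Z(v)\geq0$ for $v\in K$. For $\delta>0$ put
$$
F(\rho,\tau):=|Z(\rho^{1/p}\tau)|\,\exp\Big(-\int\log\big(Z(\tau(\omega))+\delta\big)\rho(\omega)\,d\omega\Big).
$$
This is bounded and continuous by (B) and invariant by (A). If $H_e$ bisects $\rho$, the integral in the exponent is the average of its values at the two folds. By (C), therefore, $F$ is at most the geometric mean of its values at the folds, which implies \eqref{eq:submean}. Since $F(1,v)\leq1$, Theorem \ref{chess} and the limit $\delta\to0$ give
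\begin{equation}\label{eq:general}
\log|Z(\rho^{1/p}\tau)|\leq\int\log Z(\tau(\omega))\,\rho(\omega)\,d\omega\,.
\end{equation}
Choosing $\rho=|f|^p/R^p$ and $\tau=Rf/|f|$ (arbitrary where $f=0$) we obtain (i).

Next, let $M=t_1M_1+t_2M_2$ be a convex combination of two numbers in $(0,R_0^p)$. Split the sphere into two sets of measures $t_jM_j/M$, and put $\rho=M/M_j$ and $\tau=M_j^{1/p}v$ on the $j$-th set. Then $\rho$ is a probability density and $\rho^{1/p}\tau=M^{1/p}v$. For $\psi(M):=\log Z(M^{1/p}v)$, inequality \eqref{eq:general} reads
$$
\psi(M)\leq t_1\psi(M_1)+t_2\psi(M_2)\,.
$$
Now $\psi(M)\to0=\psi(0)$ as $M\to0$, and $\psi(M)>0$ for small $M>0$ because $Z_2[v]>0$. Hence $\psi$ is finite and convex, and $\psi'(M)\geq\psi(M)/M>0$. This proves (iii). Together with (i) it verifies the hypotheses of Theorem \ref{isol}, which gives (ii).
\end{proof}

\section{The conformal chessboard estimate}

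This section contains the proof of Theorem \ref{chess}. In Subsection \ref{sec:penalty} we construct a penalty that produces a maximizer and is compatible with folding. For $N\geq2$ it breaks the conformal symmetry in a way that forces the center of mass of a maximizer to vanish. In Subsection \ref{sec:centered} we show that for such densities reflections in great spheres suffice.

\subsection{Preliminary remarks}\label{sec:prelim}

There is a smooth family of M\"obius maps $\gamma_x$, $x\in\R^{N+1}$, $|x|<1$, with $\gamma_0=\mathrm{id}$ and
\begin{equation}\label{eq:jac}
\J_{\gamma_x}(\omega)=\Big(\frac{1-|x|^2}{|\omega-x|^2}\Big)^N=1+2N\,x\cdot\omega+O(|x|^2)\,,
\end{equation}
and every M\"obius Jacobian is of this form. Each open cap $B$ equals $\gamma(H_e)$ for some $\gamma$ and $e$, and $\Theta_B:=\gamma\theta_e\gamma^{-1}$ is the inversion in $\partial B$.

Fix the auxiliary exponents $\mu:=N-\frac12$ and $q:=2N/(2N-\mu)$. We use two results of \cite[Thms.~1.2 and 1.4]{FrLi1}, transferred to the sphere.
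\begin{itemize}
\item[(FL1)] If $g\in L^q$, then $I_\mu[g]\leq\frac12(I_\mu[g^e]+I_\mu[g^{-e}])$, with equality only if $g=g\circ\theta_e$.
\item[(FL2)] If a probability density $\rho$ satisfies $\Theta_B^*\rho=\rho$ for every cap with $\int_B\rho=\frac12$, then $\gamma^*\rho=1$ for some $\gamma$.
\end{itemize}
The second one is needed only for $N=1$. The functional $W(\rho):=I_\mu[\rho^{1/q}]$ is M\"obius invariant, and it is continuous in $L^1$ by the non-sharp HLS inequality.

\subsection{The penalty}\label{sec:penalty}

For a probability density $\rho$ let
$$
E(\rho):=\begin{cases}\int\big(|\nabla u|^2+\frac{N(N-2)}4u^2\big)\,d\omega\,,\quad u:=\rho^{\frac{N-2}{2N}},&\text{if}\ N\neq2\,,\\[1ex]
\int\big(\frac14|\nabla u|^2+u\big)\,d\omega\,,\quad u:=\log\rho\,,&\text{if}\ N=2\,,\end{cases}
$$
with $E=\infty$ unless $u\in H^1$. This is the quadratic form of the conformal Laplacian, respectively Onofri's functional \cite{On}, and it is well known that $E(\gamma^*\rho)=E(\rho)$. The functional $D(\tau):=\int|\nabla\tau|^N\,d\omega\in[0,\infty]$, read as the total variation if $N=1$, is M\"obius invariant as well. We define
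$$
P(\rho,\tau):=E(\rho)+D(\tau)+\begin{cases}\int\rho\log\rho\,d\omega&\text{if}\ N\geq2\,,\\0&\text{if}\ N=1\,.\end{cases}
$$
Even reflection preserves $H^1$, $W^{1,N}$ and $BV$, and all terms are local. Hence, if $H_e$ bisects $\rho$,
\begin{equation}\label{eq:penfold}
\tfrac12\left(P(\rho^e,\tau^e)+P(\rho^{-e},\tau^{-e})\right)\leq P(\rho,\tau)\,.
\end{equation}

Let $X_0:=X$ if $N\geq2$. If $N=1$, divide the circle into three equal arcs, and let $X_0$ consist of the pairs for which each arc has $\rho$-mass $\frac13$. Since M\"obius maps act transitively on triples of points, every pair has a M\"obius image in $X_0$.

\begin{lemma}\label{compact}
$P$ is bounded below, and its sublevel sets in $X_0$ are compact.
\end{lemma}

\begin{proof}
The term $D$ is non-negative and lower semicontinuous, and a bound on it gives compactness of $\tau$ in $L^1$. The entropy is non-negative and lower semicontinuous, and a bound on it gives uniform integrability of $\rho$. We check below that $E$ is bounded below, that $u$ is bounded in $H^1$ on a sublevel set, and that $\rho$ is relatively compact in $L^1$ there. As $E$ is lower semicontinuous under weak $H^1$ convergence of $u$, this proves the lemma.

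If $N\geq3$, then $E$ is equivalent to $\|u\|_{H^1}^2$. Along a subsequence $u$ converges a.e., and then $\rho$ converges in $L^1$ by uniform integrability.

If $N=2$, then $E\geq0$ by Onofri's inequality \cite{On}, so the entropy is bounded on a sublevel set. Since $\{\rho\geq\frac12\}$ carries at least half of the mass, its measure is bounded away from zero. By the inequalities of Poincar\'e and Jensen, $-C(1+\|\nabla u\|_2)\leq\int u\leq0$. Thus $u$ is bounded in $H^1$, and we conclude as before.

If $N=1$, each of the three arcs contains a point where $u\leq1$. The components of $\{u>1\}$ therefore have length at most $4\pi/3$, and Wirtinger's inequality gives $\|u\|_2\leq1+\frac43\|u'\|_2$. Hence
$$
E\geq\|u'\|_2^2-\left(\tfrac12+\tfrac23\|u'\|_2\right)^2.
$$
So $E$ is bounded below, and on a sublevel set $u$ is bounded in $H^1\subset C^{1/2}$. Together with $\int u^{-2}=1$, the H\"older bound keeps $\min u$ away from zero. Thus $\rho=u^{-2}$ converges uniformly along a subsequence.
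\end{proof}

\subsection{A Li--Zhu lemma for centered densities}\label{sec:centered}

The first half of the next proof is the reflection argument of Lopes \cite{Lo} and Mari\c{s} \cite{Ma}, which yields axial symmetry. The vanishing center of mass then supplies one more reflection.

\begin{lemma}\label{centered}
Let $N\geq2$ and let $\rho$ be a probability density with $\int\omega\rho\,d\omega=0$. If $\rho\circ\theta_e=\rho$ whenever $\int_{H_e}\rho=\frac12$, then $\rho=1$.
\end{lemma}

\begin{proof}
The function $h(e):=\int_{H_e}\rho-\frac12$ is continuous and odd, so it has a zero on every great circle. We can thus choose successively orthonormal zeros $e_1,\ldots,e_N$. Let $a$ be a unit vector orthogonal to all of them. The map $\theta_{e_1}\cdots\theta_{e_N}$ preserves $\rho$, hence $h$, and equals $-1$ on $a^\perp$. So $h$ vanishes on $a^\perp$, and $\rho$ is invariant under all orthogonal maps fixing $a$.

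By Fubini's theorem, with a constant $c_N>0$,
$$
2\int_{e\cdot a>0}h(e)\,e\cdot a\,de=\int_{\Sph^N}h(e)\,e\cdot a\,de=c_N\int\rho(\omega)\,\omega\cdot a\,d\omega=0\,.
$$
The set $\{0<e\cdot a<1\}$ is connected, so it contains a zero $e$ of $h$. Then $\theta_e$ preserves $\rho$, and $\rho$ is also invariant under all rotations fixing $\theta_ea\neq\pm a$. Since $\mathfrak{so}(N)$ is a maximal subalgebra of $\mathfrak{so}(N+1)$, the closed group of rotations preserving $\rho$ is all of $SO(N+1)$.
\end{proof}

\subsection{Proof of Theorem \ref{chess}}

Fix $\epsilon>0$ and let $\mathcal M$ be the set of maximizers of $F-\epsilon P$ on $X$. By Lemma \ref{compact}, $\mathcal M\cap X_0$ is compact and non-empty. (For $N=1$ we use here that $F-\epsilon P$ is M\"obius invariant.)

\emph{Step 1.} Let $(\rho,\tau)\in\mathcal M$ and let $H_e$ bisect $\rho$. By \eqref{eq:submean} and \eqref{eq:penfold}, the average of $F-\epsilon P$ over the two folds is at least the maximum. So both folds belong to $\mathcal M$.

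\emph{Step 2.} We show that $\mathcal M$ contains a pair with $\rho=1$. Choose $(\rho,\tau)\in\mathcal M$ with $W(\rho)$ maximal. By Step 1 and (FL1), $\rho\circ\theta_e=\rho$ whenever $H_e$ bisects $\rho$.

Let $N\geq2$. Applying $\gamma_x^{-1}$ to the pair leaves $F$, $E$ and $D$ unchanged, and changes the entropy by
$$
-\int\rho\log\J_{\gamma_x}\,d\omega=-2N\,x\cdot\int\omega\rho\,d\omega+O(|x|^2)\,.
$$
Maximality forces $\int\omega\rho=0$, and Lemma \ref{centered} gives $\rho=1$. (Hang and Yang \cite{HaYa} obtain a vanishing center of mass in a similar way from a subcritical perturbation.)

Let $N=1$. Then every M\"obius image of $(\rho,\tau)$ lies in $\mathcal M$ and maximizes $W$ there, so it too is symmetric in each bisecting half-circle. This is the hypothesis of (FL2). Hence one of these images has density $1$.

\emph{Step 3.} Among the pairs $(1,\tau)\in\mathcal M$, which form a compact set, choose one with $I_\mu[\tau]$ maximal. Now every hemisphere is bisecting. By Step 1 and (FL1), $\tau$ is invariant under all reflections, hence constant.

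\emph{Step 4.} We have found a $v$ with $(1,v)\in\mathcal M$. Since $P(1,v)=E(1)$,
$$
F(\rho,\tau)\leq\max_{v\in K}F(1,v)+\epsilon\,\big(P(\rho,\tau)-E(1)\big)\qquad\text{on}\ X\,.
$$
Letting $\epsilon\to0$ gives the assertion for pairs with $P<\infty$. These include all smooth pairs with $\rho>0$, which are dense because $K$ is convex. \qed

\begin{remark}
For random fields, assumption (B) follows from the extensivity of the free energy at \emph{constant} coupling. Let $\phi$ be a random field with covariance proportional to $I_\lambda$. Assume that $Z(f)=\E\,e^{\phi(f)}$ is finite and satisfies $Z(f)^2\leq Z(f^e)Z(f^{-e})$ for all continuous $f$, and that $\log Z(v)\leq C(1+|v|^p)$ for constants $v$.

Being finite, convex and lower semicontinuous, $Z$ is continuous on $C(\Sph^N;\R^k)$. Maximize $\log Z(f)-\int\log Z(f(\omega))\,d\omega$ among the functions whose supremum norm and Lipschitz constant are at most a given number. This class is compact and stable under folding, so the argument of Steps 1 and 3 produces a constant maximizer, and the maximum is zero. Thus $\log Z(f)\leq C(1+\|f\|_p^p)$ for Lipschitz $f$. Since $t^n\,\E|\phi(f)|^n/n!\leq Z(tf)+Z(-tf)$, we obtain (B), with any $R_0$, by density.
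\end{remark}

\section{Isolation of the bubbles}

We turn to Theorem \ref{isol}, whose hypotheses are in force throughout this section. After rescaling, $R=1<R_0$. We write $Z_*:=Z_*(1)$ and $d(f):=\inf_{b\in\mathcal B_1}\|f-b\|_p$. The function $d$ is M\"obius invariant.

We note that $Z$ is smooth, with bounded derivatives, on every ball of radius $R_1<R_0$. Indeed, let $R_1<R_2<R_0$, $\|f\|_p\leq R_1$ and $\|g\|_p=1$. Markov's inequality for the polynomial $t\mapsto Z_n[f+tg]$ on $|t|\leq R_2-R_1$ bounds its $j$-th derivative at $0$ by $C_jn^{2j}(R_2/R_0)^n$, which is summable in $n$.

\subsection{The Hessian}

Fix a unit vector $v$ with $Z(v)=Z_*$. By rotation invariance, the derivative of $Z$ at a constant in the direction $g$ depends only on $\int g$. At $v$ it has the form $\kappa\,v\cdot\int g$, and $\kappa>0$ by hypothesis. For $g\in L^2\subset L^p$ let
$$
Q(g):=\kappa\int\big(|g|^2-(2-p)(v\cdot g)^2\big)\,d\omega-Z''(v)[g,g]\,.
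$$
Let $g$ be bounded with $\int v\cdot g=0$. Along a smooth curve of bounded functions of norm one that passes through $v$ with velocity $g$, the second derivative of $Z$ is $-Q(g)$. By maximality, and by considering the curves $v_{\gamma_{tx}}$, we find
\begin{equation}\label{eq:qpos}
Q(g)\geq0\quad\text{if}\ \int v\cdot g=0\,,\qquad\text{and}\qquad Q(\omega_jv)=0\quad\text{for all}\ j\,.
\end{equation}
Moreover, (C) gives $Z(v+tg)\leq\frac12(Z(v+tg^e)+Z(v+tg^{-e}))$ for small $t$. The terms of order $t$ cancel, and those of order $t^2$ yield $Q(g)\geq\frac12(Q(g^e)+Q(g^{-e}))$. In particular,
\begin{equation}\label{eq:qodd}
Q(g)\geq Q(g^e)\qquad\text{if}\ g\circ\theta_e=-g\,.
\end{equation}

\begin{lemma}\label{hessian}
There are $c,C>0$ such that for all $g\in L^2$
$$
Q(g)\geq c\,\|g\|_2^2-C\Big|\int g\,d\omega\Big|^2-C\Big|\int\omega\,(v\cdot g)\,d\omega\Big|^2.
$$
\end{lemma}

\begin{proof}
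Since $Q$ is $O(N+1)$ invariant, it does not couple spherical harmonics of different degrees. For a harmonic $Y$ of degree $l$ and $w\in\R^k$ we have $Q(Yw)=\|Y\|_2^2\;w\cdot Q_lw$, where
$$
Q_l=\kappa\big(1-(2-p)vv^T\big)-A_l\geq\kappa(p-1)-A_l
$$
and the symmetric matrices $A_l$ represent $Z''(v)$. By \eqref{eq:qpos}, $Q_l\geq0$ for $l\geq1$ and $Q_1v=0$. It suffices to show that $Q_l$ is uniformly positive for large $l$, that $\ker Q_1=\R v$, and that $\ker Q_l=0$ for $l\geq2$.

\emph{Step 1. Large $l$.} Recall that $Z''(v)$ is bounded on $L^p$ with $p<2$. If $N\geq2$, the harmonics $Y=\mathrm{Re}\,(\omega_1+i\omega_2)^l$ concentrate on a circle, so $\|Y\|_p/\|Y\|_2\to0$. Thus $A_l\to0$, which is enough.

Let $N=1$, with angle $t\in(-\pi,\pi]$, and let $|w|=1$. The sum of $\cos jt$ over $j=l+1,l+3,\ldots,l+2L-1$ is bounded in modulus by $\min\{L,|\sin t|^{-1}\}$, so its $L^p$ norm is $O(L^{1-1/p})$. For at least one of these $j$ we therefore have $w\cdot A_jw\leq CL^{1-2/p}$. Fix $L$, independently of $l$ and $w$, so large that this implies $w\cdot Q_jw\geq\kappa(p-1)/2$. The fold of $w\sin lt$ is $w\sin l|t|$. The mean of $\sin l|t|$ is $O(1/l)$, and its coefficient of $\cos jt$ is $4l/(\pi(l^2-j^2))$, which has modulus at least $1/(2\pi L)$ for $l\geq L$. By \eqref{eq:qodd},
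$$
w\cdot Q_lw\geq(2\pi L)^{-2}\,\kappa(p-1)/2-Cl^{-2}\,,
$$
as required.

\emph{Step 2. The kernels.} On the space $\{\int v\cdot g=0\}$ the form $Q$ is non-negative, so its zeros there form a linear space $\mathcal N$. By Step 1, $\mathcal N$ consists of polynomials. Suppose that $Q_lw=0$ with $l\geq1$, and put
$$
g:=w\,\mathrm{Im}\,(\omega_1+i\omega_2)^l-s\,v\,\omega_2\in\mathcal N\,,
$$
with $s\in\R$ chosen so that $\int_{\omega_2>0}v\cdot g=0$. The function $g$ is odd in $\omega_2$, and its fold $\tilde g=g\,\mathrm{sgn}\,\omega_2$ satisfies $\int v\cdot\tilde g=0$. By \eqref{eq:qpos} and \eqref{eq:qodd}, $\tilde g\in\mathcal N$. Two polynomials that agree on one hemisphere and are opposite on the other both vanish on the sphere. So $g=0$, which means that $w=0$, or that $l=1$ and $w\in\R v$.
\end{proof}

\subsection{The local estimate}

The next lemma follows the scheme of Bianchi and Egnell \cite{BiEg}. Because $p<2$, we split the perturbation according to its size, as in \cite{Ch}.

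\begin{lemma}\label{local}
There are $\eta_0,c_0>0$ such that $Z(f)\leq Z_*-c_0\,d(f)^2$ whenever $\|f\|_p\leq1$ and $d(f)\leq\eta_0$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence in the unit ball, whose index we suppress, with $0<d(f)\to0$ and $Z_*-Z(f)=o(d(f)^2)$. After applying M\"obius maps and passing to a subsequence, $f$ converges to a unit vector $v$ with $Z(v)=Z_*$.

A change of variables shows that $\int\omega\,(v\cdot f_{\gamma_x})$ is smooth in $(x,f)$. By \eqref{eq:jac}, its $x$-derivative at $(0,v)$ is invertible. By the implicit function theorem we may thus assume that $\int\omega\,(v\cdot f)=0$.

Write $f=v'+g$ with $v':=\int f/|\int f|$. Then $v'\to v$, $d(f)\leq\|g\|_p\to0$ and $\int g=-\alpha v'$ for a number $\alpha$. With $r(y):=|v'+y|^p-1-p\,v'\cdot y$ we have
$$
\alpha=\beta+\frac1p\int r(g)\,d\omega\,,\qquad0\leq\beta:=\frac{1-\|f\|_p^p}p\to0\,.
$$
Expanding $Z$ at $v'$ and using $Z(v')\leq Z_*$ we obtain, with $\kappa':=Z'(v')v'\to\kappa$,
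$$
Z_*-Z(f)\geq\kappa'\alpha-\tfrac12Z''(v)[g,g]-o(\|g\|_p^2)\,.
$$

For $0<\delta<\frac12$ let $g_1:=g\,\chi_{\{|g|\leq\delta\}}$ and $g_2:=g-g_1$. For $|y|\leq\delta$ one has
$$
r(y)\geq\tfrac p2\big(|y|^2-(2-p)(v'\cdot y)^2\big)-C\delta|y|^2,
$$
while $r(y)\geq c_\delta|y|^p$ for $|y|>\delta$. Also,
$$
Z''(v)[g,g]\leq Z''(v)[g_1,g_1]+\delta\|g_1\|_2^2+C_\delta\|g_2\|_p^2\,.
$$
Far out in the sequence we conclude that
\begin{align*}
Z_*-Z(f)\geq{}&\kappa'\beta+\tfrac12Q(g_1)-C\delta\|g_1\|_2^2\\
&+c_\delta\|g_2\|_p^p-C_\delta\|g_2\|_p^2-o(\|g\|_p^2)\,.
\end{align*}
Since $0\leq r(y)\leq C|y|^p$, we have $|\int g_1|\leq\beta+C\|g\|_p^p+\|g_2\|_p$. Moreover, $|\int\omega\,(v\cdot g_1)|\leq\|g_2\|_p$. Lemma \ref{hessian} therefore gives
$$
Q(g_1)\geq c\,\|g_1\|_2^2-C\beta^2-C\|g_2\|_p^2-o(\|g\|_p^2)\,.
$$
Now fix $\delta$ small. As $\beta^2=o(\beta)$ and $\|g_2\|_p^2=o(\|g_2\|_p^p)$, we arrive at $Z_*-Z(f)\geq c'\|g\|_p^2$ with $c'>0$, a contradiction.
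\end{proof}

\subsection{Proof of Theorem \ref{isol}}

Let $K$ be the closed unit ball of $\R^k$. For $(\rho,\tau)\in X$ we write $f=\rho^{1/p}\tau$; every $f$ with $\|f\|_p\leq1$ arises in this way. Let $\mathcal H(\rho)$ be the family of caps $B=\{\omega\cdot e>t\}$ with $\int_B\rho=\frac12$. It is a compact subset of $\Sph^N\times(-1,1)$ whose fiber over each $e$ is a non-empty interval, and so it is connected. With $B$ it contains the complementary cap $B^c$.

Let $f^B$ equal $f$ on $B$ and $f_{\Theta_B}$ on $B^c$. This function depends continuously on $B$ in $L^p$. For $B\in\mathcal H(\rho)$ we have $\|f^B\|_p\leq1$ and, by (A) and (C),
\begin{equation}\label{eq:caps}
Z(f)\leq\tfrac12\big(Z(f^B)+Z(f^{B^c})\big)\,.
\end{equation}

\emph{Step 1.} Let $b_n,b_n'\in\mathcal B_1$ and let $U_n$ be sets with $\liminf\int_{U_n}|b_n|^p>0$ and $\int_{U_n}|b_n-b_n'|^p\to0$. We claim that $\|b_n-b_n'\|_p\to0$.

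By M\"obius invariance we may take $b_n$ constant, so that the measure of $U_n$ stays away from zero. By \eqref{eq:jac}, any subsequence has a further one along which $b_n\to v$ and $b_n'$ converges either uniformly to a bubble or a.e.\ to zero. In both cases the limit $b'$ is real analytic. If $b'\not\equiv v$, then $|b'-v|>0$ a.e., which is incompatible with $\int_{U_n}|b_n-b_n'|^p\to0$. So $b'=v$, and the convergence is uniform.

\emph{Step 2.} We claim that there is an $\eta_1\in(0,\eta_0)$ such that, if $d(f^B)\leq\eta_1$ for all $B\in\mathcal H(\rho)$, then $d(f)<\eta_0$.

Consider a sequence of pairs with $\sup_{B\in\mathcal H(\rho)}d(f^B)\to0$, and fix $B\in\mathcal H(\rho)$ for each of them. Then $\|f\|_p^p=\frac12(\|f^B\|_p^p+\|f^{B^c}\|_p^p)\to1$, so the non-negative function $\rho-|f|^p$ tends to zero in $L^1$. Since $\mathcal H(\rho)$ is connected, it contains a cap $B'$ with
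$$
\int_{B\cap B'}\rho=\int_{B^c\cap B'}\rho=\tfrac14\,.
$$
On each of the caps $B$, $B'$ and $B^c$, the function $f$ is within $o(1)$ of an element of $\mathcal B_1$. By Step 1 these three bubbles are within $o(1)$ of each other. Hence $d(f)\to0$, which proves the claim.

\emph{Step 3.} By Lemma \ref{local} there is a $\delta>0$ such that
\begin{equation}\label{eq:moat}
Z(f)\leq Z_*-2\delta\qquad\text{if}\ \|f\|_p\leq1\ \text{and}\ \eta_1\leq d(f)\leq\eta_0\,.
\end{equation}
A constant $v\in K$ with $d(v)\geq\eta_0$ has $|v|\leq1-\eta_0$. Since $Z$ increases strictly along rays of constants, we may decrease $\delta$ so that $Z(v)\leq Z_*-\delta$ for such $v$. Define
$$
F(\rho,\tau):=\begin{cases}\big(Z(f)-Z_*+\delta\big)_+&\text{if}\ d(f)\geq\eta_0\,,\\0&\text{otherwise}\,.\end{cases}
$$
This functional is bounded and M\"obius invariant, it is continuous by \eqref{eq:moat}, and $F(1,v)=0$ for all $v\in K$.

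To verify \eqref{eq:submean} we may assume that $F(\rho,\tau)>0$. Then \eqref{eq:caps} and $Z\leq Z_*$ imply $Z(f^B)>Z_*-2\delta$ for every $B\in\mathcal H(\rho)$. So $d(f^B)$ never lies in $[\eta_1,\eta_0]$. By connectedness it is either always below or always above this interval, and Step 2 excludes the first possibility. Thus $F\geq Z-Z_*+\delta$ at all bisecting folds, and \eqref{eq:submean} follows from \eqref{eq:caps}.

Theorem \ref{chess} now shows that $F\equiv0$. In other words, $Z(f)\leq Z_*-\delta$ whenever $d(f)\geq\eta_0$. Since $d\leq2$ on the unit ball, this and Lemma \ref{local} prove \eqref{eq:stab}. \qed

\section{Examples}

We work on $\R^N$. By conformal invariance it is enough to check (C) for one half-space $H$, with reflection $\theta$. For Corollary \ref{examples} we must verify (A)--(C) with arbitrarily large $R_0$. Both \eqref{eq:ising} and \eqref{eq:coulomb} are unchanged when $f$ is multiplied by a constant sign, respectively phase, so all bubbles of a given norm give the same value.

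\subsection{The Coulomb gas}

Here $\R^k=\C$ and $Z_2=I_\lambda$. Property (A) follows from neutrality and the identity
$$
|\gamma x-\gamma y|=\big(\J_\gamma(x)\J_\gamma(y)\big)^{1/(2N)}|x-y|\,.
$$

Regard $\R^N$ as a subset of $\C$. By Cauchy's identity the kernel in \eqref{eq:coulomb} is $|\det M|^\lambda$ with $M_{ij}=(x_i-y_j)^{-1}$. For every $n\times n$ matrix with non-zero entries and $0<\lambda\leq2$ one has
\begin{equation}\label{eq:perm}
|\det M|^\lambda\leq e^n\per\big(|M_{ij}|^\lambda\big)\,.
\end{equation}
Indeed, both sides scale in the same way when a row or column is multiplied by a positive number. By Sinkhorn's theorem \cite{Si} we may thus assume that $(|M_{ij}|^\lambda)$ is doubly stochastic. Then its permanent is at least $e^{-n}$ \cite{Fri}. The rows of $M$ have Euclidean length at most one, so $|\det M|\leq1$ by Hadamard's inequality. From \eqref{eq:perm} we get $|Z_{2n}[f]|\leq(e\,I_\lambda[|f|])^n/n!$, and (B) follows from the non-sharp HLS inequality.

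Property (C) is the familiar positivity of this gas under reflection combined with charge conjugation. We include the proof. Let $H=\{\mathrm{Re}\,x>0\}$ and $\theta y=-\bar y$. A neutral configuration consists of charges $\epsilon_i=\pm1$ at points $x_i\in H$ and charges $-\epsilon_j'$ at points $\theta y_j$ with $y_j\in H$, where $\sum\epsilon_i=\sum\epsilon_j'=:m$. The two halves interact through the factor
\begin{align*}
\prod_{i,j}|x_i+\bar y_j|^{-\lambda\epsilon_i\epsilon_j'}={}&2^{\lambda m^2}\prod_i|x_i+1|^{-\lambda m\epsilon_i}\prod_j|y_j+1|^{-\lambda m\epsilon_j'}\\
&\times\exp\Big(\lambda\sum_{i,j}\epsilon_i\epsilon_j'L(x_i,y_j)\Big),
\end{align*}
where
$$
L(x,y)=\log\frac{|x+1|\,|y+1|}{2\,|x+\bar y|}=\mathrm{Re}\int_0^\infty(e^{-tx}-e^{-t})\overline{(e^{-ty}-e^{-t})}\,\frac{dt}t\,.
$$
The kernel $L$ is positive semi-definite. By Schur's product theorem, so is the interaction, as a kernel on configurations in $H$ of total charge $m$. The remaining factors in \eqref{eq:coulomb} have the form $a_f(x,\epsilon)\,\overline{a_{f\circ\theta}(y,\epsilon')}$, where $a_f$ depends only on $f|_H$. All sums and integrals converge absolutely by \eqref{eq:perm}. Hence $Z(f)=\langle a_f,a_{f\circ\theta}\rangle$ for a positive semi-definite Hermitian form, and (C) is its Schwarz inequality.

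\subsection{The Ising model}

Let $S_{2n}$ denote the square root in \eqref{eq:ising}, and put $S_n=0$ for odd $n$. Up to a normalization of the spin, these functions are the pointwise scaling limits of the spin correlations of the critical model on $\mathbb Z^2$; see \cite{Du} and also \cite{ChHoIz}.

Property (A) can be read off from the formula, as for the Coulomb gas. By Newman's Gaussian inequality \cite{Ne}, which passes to the limit, $S_{2n}$ is at most the sum over pairings of products of $S_2(x,y)=|x-y|^{-1/4}$. Therefore $|Z_{2n}[f]|\leq(I_{1/4}[|f|]/2)^n/n!$, which gives (B).

The lattice model is reflection positive in a coordinate axis \cite{FrIsLiSi}. In the limit,
$$
S_{m+n}(x_1,\ldots,x_m,\theta y_1,\ldots,\theta y_n)
$$
is thus a positive semi-definite kernel on finite configurations in $H$. Splitting each integral in \eqref{eq:ising} into $H$ and $\theta H$, we obtain (C) as before. This finishes the proof of Corollary \ref{examples}.

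\subsection{A determinant in three dimensions}\label{sec:det}

Theorem \ref{chess} also applies beyond the radius of convergence of the series. For $0\leq V\in L^{3/2}(\R^3)$ let $T_V:=(-\Delta)^{-1/2}V(-\Delta)^{-1/2}$.

\begin{corollary}
With $s:=(2\pi^2)^{-2/3}\|V\|_{3/2}$ one has
$$
\tr\big(T_V-\log(1+T_V)\big)\leq\sum_{j=1}^\infty j^2\left(\frac s{j^2-\frac14}-\log\Big(1+\frac s{j^2-\frac14}\Big)\right),
$$
and equality holds for $V=4s(1+|x|^2)^{-2}$.
\end{corollary}

\begin{proof}
Take $N=3$, $\lambda=2$ and $p=3/2$, and call the left side $\Phi(V)=-\log\det_2(1+T_V)$. Since $\tr T_V^2=(4\pi)^{-2}I_2[V]$ and $0\leq\Phi(V)\leq\frac12\tr T_V^2$, the functional $\Phi$ is continuous, and bounded on bounded sets. A M\"obius map changes $T_V$ by a unitary equivalence. Finally,
$$
e^{\Phi(V)/2}=\E\exp\Big(-\tfrac12\int V\,{:}\phi^2{:}\,dx\Big)
$$
for the massless free field $\phi$. This field is reflection positive and its Wick square is local \cite{GlJa}, so $\Phi(V)$ is at most the average of $\Phi$ over the two folds.

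We apply Theorem \ref{chess} to $F(\rho,\tau)=\Phi(\rho^{2/3}\tau)$ with $K=[0,\|V\|_{3/2}]$. On $\Sph^3$ the conformal Laplacian has the eigenvalues $j^2-\frac14$, $j\geq1$, with multiplicities $j^2$. For the bubble $4s(1+|x|^2)^{-2}$, whose norm is $(2\pi^2)^{2/3}s$, the eigenvalues of $T_V$ are therefore $s/(j^2-\frac14)$. The resulting sum increases with $s$, and the claim follows.
\end{proof}

\end{document}
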